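\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{ex}{Example}[section]
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}

\title{Strong Multiplicity One for Resonances\\ of Smooth Hyperbolic Flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the zeros and poles of the Ruelle zeta function of a $C^\infty$ Anosov flow determine
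the periods of its closed orbits, with multiplicities. This was known under stronger regularity
assumptions, through a global trace formula involving all resonances. We need only those in a strip
$\Re s>-A$ with $A>(2n+1)h$, where $n$ is the dimension and $h$ the entropy. In a wider strip,
$O(r^\theta)$ of the zeros and poles up to height $r$ may be discarded, for any given $\theta<1$.
This fails for $\theta=1$.

The proof combines the local trace formula with a congruence satisfied by the $p$-th iterates of closed orbits,
where $p$ is a large prime. It uses no positivity, and so it also produces infinitely many zeros or poles for every
nonconstant dynamical $L$-function defined over a number field. As a further application, the scattering
resonances of a convex co-compact hyperbolic manifold of any dimension with critical exponent less than $1$
determine its length spectrum.
\end{abstract}

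\noindent
{\bf Mathematics Subject Classification}\quad 37C30, 37D20, 11M36, 58J53

\section{Introduction}
The periods of a hyperbolic flow are encoded in its Ruelle zeta function
\begin{equation}\label{zeta}
\zeta(s)=\prod_\gamma\bigl(1-e^{-s\ell(\gamma)}\bigr)^{-1}\qquad(\Re s\gg1),
\end{equation}
where $\gamma$ runs through the primitive closed orbits and $\ell(\gamma)$ is the period.
For instance, let $B=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$, and suspend the automorphisms
$B$ and $-B$ of the torus with roof $1$. The first flow has one orbit of period $1$, the second has five, and
their zeta functions are
\begin{equation}\label{cat}
\frac{(1-e^{-s})^2}{1-3e^{-s}+e^{-2s}}\qquad\text{and}\qquad\frac{(1+e^{-s})^2}{1-3e^{-s}+e^{-2s}}.
\end{equation}
These have the same zeros and poles in $\Re s>0$, but they can be told apart on the line $\Re s=0$.
The problem treated in this paper is whether flows with different periods can always be told apart by
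their zeros and poles.

For every $C^\infty$ Anosov flow, $\zeta(s)$ is meromorphic on $\C$, and its zeros and poles are
Pollicott--Ruelle resonances on differential forms. This is due to Giulietti--Liverani--Pollicott \cite{GLP},
with a second proof by Dyatlov--Zworski \cite{DZ}; see \cite{BS} for the nonorientable case and \cite{DG,DG2}
for Axiom A flows. For the geodesic flow of a closed hyperbolic surface our problem is answered by the theorem
of Huber \cite{Hu}. Bhagwat--Rajan \cite{BR} and Kelmer \cite{Ke} proved strong multiplicity one theorems for
locally symmetric spaces, in which a finite or sparse part of the spectrum is allowed to be unknown.

Beyond the locally symmetric case the known answers depend on regularity. If two zeta functions of finite order
have the same divisor, they are equal by Hadamard's factorization theorem. Finite order was proved for analytic
flows by Rugh \cite{Ru} and Fried \cite{Fr}, and for Gevrey flows by Guedes Bonthonneau--J\'ez\'equel \cite{BJ}.
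The global trace formula proposed in \cite{DZ} would also suffice, and J\'ez\'equel \cite{J2} proved it in certain
ultradifferentiable classes. However, he also showed in \cite{J1} that its analogue fails for $C^\infty$ weighted hyperbolic maps.

For a general $C^\infty$ flow we have the local trace formula of Jin--Zworski \cite{JZ} and Jin--Tao \cite{JT1,JT}.
Its remainder term can absorb any finite number of closed orbits, so by itself it says nothing about a given period.
To our knowledge the problem has remained open in this generality.

The difficulty is to exclude that the quotient of two zeta functions is a function without zeros or poles,
such as $\exp(e^{-s})$. This particular function is excluded by the identity
$$
\exp(e^{-s})=\prod_{k\ge1}\bigl(1-e^{-ks}\bigr)^{-\mu(k)/k}\qquad(\Re s>0),
$$
because the numbers of orbits of prime period $p$ in the two flows would differ by $1/p$.
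The same obstruction is present in general. A discrepancy at a period $\tau$ reappears at $p\tau$ through
the $p$-th iterates, with the weight $1/p$, and no other closed orbit of nearby period has $p$ in its denominator.
Hence the discrepancy is never cancelled. We show that what remains of it is too large for the remainder of the
local trace formula once $p$ is large.

\begin{definition}
A \textit{hyperbolic flow} $K$ is a compact, locally maximal hyperbolic set without fixed points for a
$C^\infty$ flow, on which the stable bundle $E_s$ has constant rank. Its \textit{dimension} is that of the
ambient manifold, and its \textit{entropy} is the topological entropy of the flow on $K$.
Its zeta function is \eqref{zeta}, taken over the closed orbits in $K$.
\end{definition}

Anosov flows are the case in which $K$ is the whole manifold.

\begin{definition}
For a nonzero meromorphic function $f$ on $\C$ and $A,r>0$, put
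$$
D_A(r;f)=\sum_{\Re s>-A,\ |s|\le r}|\ord_sf|.
$$
\end{definition}

Thus $D_A(r;\zeta_1/\zeta_2)$ counts the zeros and poles at which $\zeta_1$ and $\zeta_2$ disagree.

\begin{thm}[a part of Theorem \ref{main}]\label{intro}
Let $K_1$ and $K_2$ be hyperbolic flows of dimension at most $n$ and entropy at most $h$, with zeta functions
$\zeta_1$ and $\zeta_2$. Then the three conditions below are equivalent.
\begin{enumerate}[\upshape(i)]
\item The primitive closed orbits of $K_1$ and $K_2$ have the same periods, with the same multiplicities.
\item For some $A>(2n+1)h$, the functions $\zeta_1$ and $\zeta_2$ have the same divisor in $\Re s>-A$.
\item For some $0\le\theta<1$ and some $A>(4n+2)h/(1-\theta)$, we have
$D_A(r;\zeta_1/\zeta_2)=O(r^\theta)$ along a sequence $r\to\infty$.
\end{enumerate}
\end{thm}

No mixing, genericity or separation of the periods is assumed. In particular, the divisor of $\zeta$ in one strip
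determines its divisor in the whole plane. We do not know of an earlier result of this kind even for general analytic flows.
The pair \eqref{cat} shows that $\theta=1$ cannot be allowed in (iii), and that the strip in (ii) must contain the line $\Re s=0$.

We give three consequences of the theorem and its proof.

\begin{ex}[Negative curvature (Corollary \ref{anosov})]
Let $M$ be a closed $C^\infty$ Riemannian manifold of dimension $m$ and negative curvature, whose geodesic flow
has entropy $h$. For any $A>(4m-1)h$, the Pollicott--Ruelle resonances on forms in $\Re s>-A$ determine
the lengths of the closed geodesics of $M$, with multiplicities.
\end{ex}

\begin{ex}[Existence of twisted resonances (Corollary \ref{twist})]
Twist \eqref{zeta} by a representation of the fundamental group defined over a number field, for example one
with finite image. Unless the resulting $L$-function is identically $1$, for every $\theta<1$ it has at least $r^\theta$
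zeros and poles up to height $r$ in some strip, for all large $r$. The lower bounds of \cite{JZ,JT} for scalar resonances
use the positivity of the trace, which is lost here.
\end{ex}

\begin{ex}[Scattering resonances (Theorem \ref{cc})]
Let $X$ be a convex co-compact hyperbolic manifold with critical exponent $\delta<1$.
The resonances of its Laplacian determine its length spectrum with multiplicities.
For surfaces this is a theorem of Borthwick--Judge--Perry \cite{BJP}, and in that case we show that the resonances in
$\Re s>-\delta^2-\eps$ are enough.
\end{ex}

\section{Periods and resonances of hyperbolic flows}
Let $K$ be a hyperbolic flow of entropy at most $h$. It is expansive, so by \cite{BW}
\begin{equation}\label{growth}
\#\{\gamma\mid\ell(\gamma)\le T\}\le e^{(h+o(1))T}\qquad(T\to\infty).
\end{equation}
The periods are bounded away from $0$, and hence the same bound holds for the number of pairs $(\gamma,k)$ with
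$k\ge1$ and $k\ell(\gamma)\le T$.

Let $F$ be a flat complex vector bundle on a neighbourhood of $K$, and let $\rho(\gamma)$ be its holonomy along $\gamma$. Put
$$
L(s,F)=\prod_\gamma\det\bigl(1-\rho(\gamma)e^{-s\ell(\gamma)}\bigr)^{-1}\qquad(\Re s\gg1).
$$
We allow $K=\emptyset$, in which case $L=1$.

\begin{definition}\label{type}
Let $E\subset\C$ be a number field, $q\ge1$ an integer and $\beta\ge0$. We say that $F$ has \textit{type} $(E,q,\beta)$
if for all $\gamma$, all $k\ge1$ and all eigenvalues $\alpha$ of $\rho(\gamma)$:
\begin{enumerate}[(a)]
\item $\tr\rho(\gamma)^k\in E$;
\item $q^{\lceil k\ell(\gamma)\rceil}\alpha^k$ is an algebraic integer;
\item every conjugate of $\alpha$ has modulus at most $e^{\beta\ell(\gamma)}$.
\end{enumerate}
\end{definition}

\begin{rem}\label{types}
The trivial bundle has type $(\Q,1,0)$. A bundle with finite holonomy group has type $(E,1,0)$, where $E$ is the
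field of values of its character. A bundle whose holonomy representation takes values in $\mathrm{GL}_b(E)$ has type
$(E,q,\beta)$ for some $q$ and $\beta$. Indeed, $K$ has a neighbourhood which is a compact manifold with boundary,
and $\rho(\gamma)$ is conjugate to a product of $O(\ell(\gamma))$ matrices from a fixed finite subset of $\mathrm{GL}_b(E)$.
\end{rem}

We recall the analytic input. Any neighbourhood of $K$ contains a compact neighbourhood $U$ on which the flow,
after a modification of its generator $V$ near $\partial U$, is an open hyperbolic system in the sense of \cite{DG}
with trapped set $K$; see \cite{CE,GMT,DG2}. For an Anosov flow, $U$ is the whole manifold.
Let $\mathcal E$ be a smooth vector bundle on $U$, with a first order operator $\mathbf V$ such that
$\mathbf V(fu)=(Vf)u+f\mathbf Vu$. Denote by $\alpha_\gamma$ the resulting parallel transport along $\gamma$, and by
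$P_\gamma$ the derivative of the flow at time $-\ell(\gamma)$ on $E_s\oplus E_u$.
Let $m_{\mathcal E}(s)\ge0$ be the multiplicity of $s$ as a Pollicott--Ruelle resonance, that is, as a pole of the
meromorphic continuation of $(\mathbf V+s)^{-1}$. Put
$$
u_{\mathcal E}(t)=\sum_\gamma\sum_{k\ge1}\frac{\ell(\gamma)\tr\alpha_\gamma^k}{|\det(1-P_\gamma^k)|}\,\delta_0\bigl(t-k\ell(\gamma)\bigr),
$$
where $\delta_0$ is the Dirac mass.

\begin{thm}[Dyatlov--Guillarmou, Jin--Zworski, Jin--Tao]\label{local}
Let $n=\dim U$.
\begin{enumerate}[\upshape(i)]
\item The Laplace transform of $u_{\mathcal E}$ extends meromorphically to $\C$. Its poles are simple, and its residue
at $s$ is $m_{\mathcal E}(s)$.
\item For every $A>0$, the number of resonances with $\Re s>-A$ and $|s|\le r$ is $O(r^{n+1})$.
\item For every $A>0$ there is a tempered distribution $R_A$ supported in $[0,\infty)$ such that
$$
u_{\mathcal E}(t)=\sum_{\Re s>-A}m_{\mathcal E}(s)e^{st}+R_A(t)\qquad\text{in }\mathcal D'(0,\infty).
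$$
For every $\eps>0$, the Laplace transform of $R_A$ is holomorphic and $O((1+|s|)^{2n+1+\eps})$ in $\Re s>-A+\eps$.
\end{enumerate}
\end{thm}

Part (i) is \cite[Theorem 4]{DG}. Parts (ii) and (iii) are the upper bound and the local trace formula of \cite{JT},
where vector bundles are treated in \S6.1; see also \cite[\S3]{Pe}. They extend \cite{JZ,JT1}.

\begin{thm}\label{main}
For $i=1,2$, let $K_i$ be a hyperbolic flow of dimension at most $n$ and entropy at most $h$, with a flat bundle $F_i$
of type $(E,q,\beta)$. Put $L_i(s)=L(s,F_i)$ and
$$
N=2n+1,\qquad d=[E:\Q],\qquad \kappa=d\log q+(d-1)(h+\beta).
$$
Then $L_1$ and $L_2$ are meromorphic on $\C$, and the three conditions below are equivalent.
\begin{enumerate}[\upshape(i)]
\item $L_1=L_2$.
\item For some $A>Nh+\kappa$, the quotient $L_1/L_2$ has no zeros or poles in $\Re s>-A$.
\item For some $0\le\theta<1$ and some
$$
A>\kappa+\frac{N(2h+\beta+\kappa)}{1-\theta},
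$$
we have $D_A(r;L_1/L_2)=O(r^\theta)$ along a sequence $r\to\infty$.
\end{enumerate}
\end{thm}

The proof rests on two propositions, the first arithmetic and the second analytic.
From now on $\gamma$ runs through the primitive closed orbits of the disjoint union of $K_1$ and $K_2$.
We put $\omega_\gamma=1$ on $K_1$ and $\omega_\gamma=-1$ on $K_2$. Then
\begin{equation}\label{c}
\log\frac{L_1(s)}{L_2(s)}=\sum_{t>0}c(t)e^{-st},\qquad
c(t)=\sum_{\substack{(\gamma,k)\\ k\ell(\gamma)=t}}\frac{\omega_\gamma\tr\rho(\gamma)^k}{k}.
\end{equation}
The first proposition uses the classical congruence $\tr M^p\equiv(\tr M)^p$ modulo $p$, which is familiar in
dynamics from the congruences for fixed point indices of iterated maps \cite{Do}.

\begin{prop}\label{arith}
Suppose that $c(\tau)\ne0$. Let $p\to\infty$ through the primes, and put $T=p\tau$. Then
\begin{equation}\label{lower}
\Bigl|\sum_{t\in I}c(t)\Bigr|\ge e^{-(\kappa+o(1))T}
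\end{equation}
uniformly for all intervals $I$ with $T\in I\subset[T-1,T+1]$.
\end{prop}

\begin{proof}
Write
$$
S=\sum_{t\in I}c(t)=\sum_{k\ell(\gamma)\in I}\frac{\omega_\gamma\tr\rho(\gamma)^k}{k}\in E.
$$

First we show that $S\ne0$. Consider a term with $p\mid k$, say $k=pj$. Then $|j\ell(\gamma)-\tau|\le1/p$.
By \eqref{growth} only finitely many pairs $(\gamma,j)$ satisfy $j\ell(\gamma)\le\tau+1$, so for large $p$ this forces
$j\ell(\gamma)=\tau$. Conversely, every pair with $j\ell(\gamma)=\tau$ gives such a term, since $T\in I$. Therefore
\begin{equation}\label{split}
pS=\sum_{j\ell(\gamma)=\tau}\frac{\omega_\gamma\tr\rho(\gamma)^{pj}}{j}
+p\sum_{\substack{k\ell(\gamma)\in I\\ p\nmid k}}\frac{\omega_\gamma\tr\rho(\gamma)^k}{k}.
\end{equation}
Let $v$ be a valuation of $\overline\Q$ above $p$. For large $p$, the fixed nonzero algebraic number $c(\tau)$ is a $v$-unit,
and $p$ divides neither $q$ nor any of the finitely many $j$ in the first sum. By Definition \ref{type}(b), all eigenvalues
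of all $\rho(\gamma)$ are then $v$-integral. Reduce \eqref{split} to the residue field of $v$, which has characteristic $p$.
The second term vanishes, while $\tr\rho(\gamma)^{pj}\equiv(\tr\rho(\gamma)^j)^p$ and
$\omega_\gamma/j\equiv(\omega_\gamma/j)^p$. Hence
$$
pS\equiv c(\tau)^p\not\equiv0,
$$
and so $S\ne0$.

Next we bound the least common multiple $Q$ of the integers $k$ occurring in $S$. Fix $\eps>0$.
By Chebyshev's estimate, those with $k\le\eps T$ have least common multiple at most $e^{2\eps T}$.
If $k>\eps T$ and $T\ge1$, then $\ell(\gamma)\le(T+1)/k\le2/\eps$. There are $O_\eps(1)$ such orbits $\gamma$.
Each of them occurs with at most $1+2/\ell(\gamma)$ values of $k$, because $I$ has length at most $2$, and each $k$ is $O(T)$.
Thus $Q\le e^{2\eps T}T^{O_\eps(1)}$. Since $\eps$ is arbitrary,
$$
Q\le e^{o(T)}
$$
uniformly in $I$.

By Definition \ref{type}(b), the number $q^{\lceil T+1\rceil}QS$ is a nonzero algebraic integer of $E$, so its norm has
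modulus at least $1$. By Definition \ref{type}(c) and \eqref{growth}, the image of $S$ under each embedding of $E$ has modulus
at most $e^{(h+\beta+o(1))T}$. Consequently
$$
1\le\bigl(q^{T+2}Q\bigr)^d\,|S|\,e^{(d-1)(h+\beta+o(1))T},
$$
which is \eqref{lower}.
\end{proof}

For $\psi\in C_c^\infty(0,\infty)$ we write $\widetilde\psi(s)=\int\psi(t)e^{st}\,dt$. In the second proposition a
trace formula is tested against functions of exponentially small support. This device goes back to Ikawa \cite{Ik} and
Guillop\'e--Zworski \cite{GZ}, and it is the one used in \cite{JZ,JT}. Our test functions must take only the values $0$ and $1$
at the periods, so that the sum to be estimated is the algebraic number of Proposition \ref{arith}.

\begin{prop}\label{anal}
Let $h,\kappa,\sigma_0\ge0$, $N>0$ and $A>Nh+\kappa$. Let $c$ be a function on $(0,\infty)$ whose support has at most
$e^{(h+o(1))T}$ points in $(0,T]$, and which satisfies the conclusion of Proposition \ref{arith} for some $\tau>0$.
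Let $\nu$ be an integer-valued function on $\Re s>-A$, vanishing for $\Re s>\sigma_0$, such that
$D(r)=\sum_{|s|\le r}|\nu(s)|$ is bounded by a polynomial in $r$. Suppose that for every small $\eps>0$, uniformly in
$\psi\in C_c^\infty(0,\infty)$,
\begin{equation}\label{trace}
\Bigl|\sum_t t\,c(t)\psi(t)-\sum_s\nu(s)\widetilde\psi(s)\Bigr|
\ll_\eps\sup_{-A\le\Re s\le-A+\eps}(1+|s|)^{N+1+\eps}|\widetilde\psi(s)|.
\end{equation}
Then $\nu$ is not identically zero, and
\begin{equation}\label{count}
\liminf_{r\to\infty}\frac{\log D(r)}{\log r}\ge1-\frac{N(h+\sigma_0+\kappa)}{A-\kappa}.
\end{equation}
\end{prop}

\begin{proof}
Fix $a$ with $h<a<(A-\kappa)/N$, and take $\eps>0$ so small that
\begin{equation}\label{small}
h+\eps<a,\qquad A-\eps-a(N+\eps)\ge\kappa+2\eps.
\end{equation}
Let $p$ be a large prime, and put
$$
T=p\tau,\qquad \eta=e^{-aT},\qquad w=e^{-(a-h-\eps)T}<1.
$$
Each of the intervals $(T-w,T)$ and $(T,T+w)$ has length $\eta e^{(h+\eps)T}$ and contains at most $e^{(h+\eps/2)T}$
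points of the support of $c$. Hence they contain closed intervals $J_-$ and $J_+$, respectively, of length $\eta$ and
disjoint from that support. Let $I$ be the interval between $J_-$ and $J_+$, so that $T\in I$.
Choose a smooth function $\phi$ with $0\le\phi\le1$, equal to $1$ on $I$ and to $0$ outside $J_-\cup I\cup J_+$, such that
$|\phi^{(j)}|\ll_j\eta^{-j}$. Put $\psi(t)=\phi(t)/t$. By \eqref{lower},
\begin{equation}\label{geom}
\Bigl|\sum_t t\,c(t)\psi(t)\Bigr|=\Bigl|\sum_{t\in I}c(t)\Bigr|\ge e^{-(\kappa+\eps)T}.
\end{equation}

The derivatives of $\phi$ are supported in $J_-\cup J_+$. Thus $\|\psi\|_{L^1}\ll w$ and
$\|\psi^{(j)}\|_{L^1}\ll_j\eta^{1-j}$ for $j\ge1$. Integration by parts gives, for $-A\le\Re s\le\sigma_0$ and every $j\ge0$,
\begin{equation}\label{decay}
|\widetilde\psi(s)|\ll_je^{T\Re s}\min\Bigl\{w,\ \frac1{(1+|s|)(1+\eta|s|)^j}\Bigr\}.
\end{equation}
By \eqref{decay} and \eqref{small}, the right hand side of \eqref{trace} is
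$$
\ll e^{-(A-\eps)T}\eta^{-N-\eps}\le e^{-(\kappa+2\eps)T}.
$$
Comparing with \eqref{geom}, we obtain for large $p$
\begin{equation}\label{spec}
\Bigl|\sum_s\nu(s)\widetilde\psi(s)\Bigr|\ge\tfrac12e^{-(\kappa+\eps)T}.
\end{equation}
In particular $\nu$ is not identically zero. Then $D(r)\ge1$ for large $r$, which proves \eqref{count} unless its right hand
side is positive. In the latter case we may assume that $a>h+\sigma_0+\kappa+2\eps$.

Let $r$ be large. By the prime number theorem we can choose $p$ with
$$
\frac{\log r}{a+2\eps}\le T\le\frac{\log r}{a+\eps}.
$$
For $|s|>r$ we then have $\eta|s|\ge|s|^{\eps/(a+\eps)}$. Since $D$ is polynomially bounded, \eqref{decay} with a large $j$
shows that these $s$ contribute $O(e^{-(\kappa+2\eps)T})$ to \eqref{spec}. The other $s$ contribute
$O(D(r)we^{\sigma_0T})$. Hence
$$
D(r)\gg e^{(a-h-\sigma_0-\kappa-2\eps)T}\ge r^{(a-h-\sigma_0-\kappa-2\eps)/(a+2\eps)}.
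$$
Letting $\eps\to0$ and then $a\to(A-\kappa)/N$ gives \eqref{count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first derive a trace formula for a single pair $(K,F)$, using the standard decomposition into forms \cite{DZ,BS}.
Extend $E_s$ continuously to a neighbourhood of $K$, and let $\mathfrak o$ be its orientation bundle. This is a flat line
bundle, whose holonomy along $\gamma$ is the sign $\mathfrak o_\gamma$ of $\det(P_\gamma|_{E_s})$.
Take $U$ so small that $\mathfrak o$ and $F$ are defined on it. Let $V^\perp\subset T^*U$ be the annihilator of $V$, and put
\begin{equation}\label{bundles}
\mathcal E_j=\textstyle\bigwedge^jV^\perp\otimes\mathfrak o\otimes F\qquad(0\le j<\dim U),
\end{equation}
with $\mathbf V$ the Lie derivative twisted by the flat connection. On $\mathcal E_j$ we have
$$
\tr\alpha_\gamma^k=\mathfrak o_\gamma^k\,\tr\bigl(\textstyle\bigwedge^jP_\gamma^k\bigr)\tr\rho(\gamma)^k.
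$$
The eigenvalues of $P_\gamma$ have modulus greater than $1$ on $E_s$ and less than $1$ on $E_u$. Hence
$\det(1-P_\gamma^k)=\sum_j(-1)^j\tr\bigwedge^jP_\gamma^k$ has the sign $(-1)^{\dim E_s}\mathfrak o_\gamma^k$, and
\begin{equation}\label{alt}
\sum_j(-1)^{j+\dim E_s}u_{\mathcal E_j}(t)=\sum_\gamma\sum_{k\ge1}\ell(\gamma)\tr\rho(\gamma)^k\,\delta_0\bigl(t-k\ell(\gamma)\bigr).
\end{equation}
The Laplace transform of the right hand side is $-L'/L$. By Theorem \ref{local}(i) it has simple poles with integer residues.
So $L$ is meromorphic on $\C$, and
\begin{equation}\label{ord}
-\ord_sL=\sum_j(-1)^{j+\dim E_s}m_{\mathcal E_j}(s).
\end{equation}
If $R_A$ is one of the remainders in Theorem \ref{local}(iii) and $\mathcal R_A$ is its Laplace transform, then Laplace
inversion and a shift of the contour give
$$
\langle R_A,\psi\rangle=\frac1{2\pi i}\int_{\Re s=-A+\eps}\mathcal R_A(s)\widetilde\psi(s)\,ds.
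$$
On this line $\mathcal R_A(s)\ll(1+|s|)^{N+\eps/2}$, so the integral is bounded by a constant times the right hand side of \eqref{trace}.

Now subtract the identity \eqref{alt} for $(K_2,F_2)$ from that for $(K_1,F_1)$. We find that \eqref{trace} holds for every
$A>0$, with $c$ as in \eqref{c} and $\nu(s)=-\ord_s(L_1/L_2)$. The function $D(r)=D_A(r;L_1/L_2)$ is polynomially bounded by
Theorem \ref{local}(ii). Both Euler products converge absolutely for $\Re s>h+\beta$, so we may take $\sigma_0=h+\beta$.

Clearly (i) implies (ii) and (iii). If (i) fails, then $c(\tau)\ne0$ for some $\tau$, and Propositions \ref{arith}
and \ref{anal} apply for every $A>Nh+\kappa$. The nonvanishing of $\nu$ shows that (ii) fails. For $A$ and $\theta$ as in (iii)
we have $A>Nh+\kappa$, and the right hand side of \eqref{count} exceeds $\theta$. So (iii) fails as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro}]
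For trivial bundles $\beta=\kappa=0$. It remains to see that $\zeta_1=\zeta_2$ implies condition (i) of Theorem \ref{intro}.
Otherwise let $\tau$ be the least period whose multiplicities differ. The terms with $k\ge2$ in $c(\tau)$ cancel, so $c(\tau)$
is the difference of these multiplicities. It is nonzero, and hence $\zeta_1\ne\zeta_2$.
\end{proof}

\section{Resonances in geometric examples}
\subsection{Anosov flows}
By the \textit{resonances in degree $j$} of an Anosov flow we mean those on the bundle \eqref{bundles} with $F$ trivial.
If $E_s$ is orientable, they are the usual resonances on $j$-forms annihilated by contraction with $V$.

\begin{cor}\label{anosov}
Consider two $C^\infty$ Anosov flows on closed manifolds of dimension $n$, with entropy at most $h$.
Suppose that for some $A>(2n+1)h$ they have the same resonances in $\Re s>-A$ in each degree, with multiplicities.
Then they have the same primitive periods, with multiplicities.
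\end{cor}

\begin{proof}
By \eqref{ord}, one of $\zeta_1/\zeta_2$ and $\zeta_1\zeta_2$ has no zeros or poles in $\Re s>-A$, according to the parities
of the two stable dimensions. The Dirichlet series for $\log(\zeta_1\zeta_2)$ has nonnegative coefficients and diverges at $s=0$.
By Landau's theorem it has a singularity at a real point $s\ge0$, so the second case cannot occur.
Theorem \ref{intro} now applies.
\end{proof}

\begin{rem}
Resonances on functions are not enough. For both flows in \eqref{cat} the scalar distribution $u_{\mathcal E}$ equals
$\sum_{k\ge1}\delta_0(t-k)$, so both have the scalar resonances $2\pi i\Z$.
\end{rem}

\subsection{Dynamical $L$-functions}
Taking $K_2=\emptyset$ in Theorem \ref{main} and using Remark \ref{types}, we obtain the following.

\begin{cor}\label{twist}
Let $K$ be a hyperbolic flow, and $F$ a flat bundle whose holonomy representation is defined over a number field.
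If $L(s,F)$ is not identically $1$, then for every $0\le\theta<1$ there is $A>0$ such that
$$
D_A\bigl(r;L(\,\cdot\,,F)\bigr)\ge r^\theta\qquad\text{for all large }r.
$$
If the holonomy group is finite and its character is rational, any $A>(4n+2)h/(1-\theta)$ will do.
\end{cor}

\begin{rem}
The excluded case occurs. Suspend a horseshoe on the symbols $0,1$ with constant roof, and let the holonomy be $-1$ to the
number of occurrences of the symbol $1$. Then every $c(t)$ vanishes. On the other hand, $L$ is nonconstant whenever the sum
of $\tr\rho(\gamma)$ over the orbits of least period is nonzero.
\end{rem}

\begin{ex}[Several convex obstacles]\label{billiard}
Let $\mathcal O_1,\dots,\mathcal O_b\subset\R^m$, with $b\ge3$ and $m\ge2$, be disjoint compact convex bodies with $C^\infty$
boundaries of positive curvature. Assume that none meets the convex hull of two others. The trapped set of the billiard
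in their exterior is a hyperbolic flow of dimension $2m-1$ \cite{DSW,CP}. It carries a flat line bundle with holonomy
$(-1)^{m(\gamma)}$, where $m(\gamma)$ is the number of reflections \cite[\S4]{CP}. Let $d_0$ be the least distance between two
obstacles. We have $\ell(\gamma)\ge m(\gamma)d_0$, so the least period is $2d_0$ and is attained only with $m(\gamma)=2$.
Therefore
$$
L(s)=\prod_\gamma\bigl(1-(-1)^{m(\gamma)}e^{-s\ell(\gamma)}\bigr)^{-1}
$$
is nonconstant. It satisfies $D_A(r;L)\ge r^\theta$ for large $r$, whenever $0\le\theta<1$ and $A>(8m-2)h/(1-\theta)$.
\end{ex}

\subsection{Convex co-compact hyperbolic manifolds}
Let $X$ be an orientable, nonelementary, convex co-compact hyperbolic manifold of dimension $m$ and infinite volume.
Its \textit{resonances} are the poles of the meromorphic continuation of $(\Delta_X-s(m-1-s))^{-1}$.
The trapped set of its geodesic flow is a hyperbolic flow, whose entropy is the critical exponent of $X$.
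The Selberg zeta function is given for $\Re s\gg1$ by
\begin{equation}\label{selberg}
\log Z_X(s)=-\sum_\gamma\sum_{k\ge1}\frac{e^{-sk\ell(\gamma)}}{k\det(1-e^{-k\ell(\gamma)}g_\gamma^k)},
\end{equation}
where $g_\gamma\in \mathrm{SO}(m-1)$ is the rotation along $\gamma$. We use two known facts.
\begin{enumerate}[(Z1)]
\item $Z_X$ is a quotient of entire functions of finite order. Its order at a nonreal point $s$ is the multiplicity of $s$ as
a resonance \cite{PP,BO,BP}.
\item If $m=2$, then $Z_X$ is entire, and its order at any $s\notin\{0,-1,-2,\dots\}$ is the multiplicity of $s$ as a
resonance \cite{BJP}. If the critical exponent is at most $\delta$, then $\log|Z_X(s)|\le C(1+|s|)^\delta$ in every vertical
strip, by Guillop\'e--Lin--Zworski \cite{GLZ} together with \cite{Bu}.
\end{enumerate}
The bound in (Z2) was used by Jakobson--Naud \cite{JN} to find a strip containing infinitely many resonances of one surface.

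\begin{thm}\label{cc}
Let $X_1$ and $X_2$ be as above, with critical exponents at most $\delta<1$. Each of the following conditions implies that they have
the same primitive length spectrum, with multiplicities.
\begin{enumerate}[\upshape(i)]
\item Their resonances coincide, with multiplicities, apart from finitely many in each vertical strip.
\item They are surfaces, and for some $A>\delta^2$ their resonances in $\Re s>-A$ coincide, with multiplicities.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose that the length spectra differ. Let $c$ be given by \eqref{c} for the two geodesic flows with trivial bundles.
Then $c(\tau)\ne0$ for some $\tau$, and \eqref{lower} holds with $\kappa=0$. Put $f=Z_{X_2}/Z_{X_1}$ and write
$\log f(s)=\sum_tc^*(t)e^{-st}$. The determinant in \eqref{selberg} is $1+O(e^{-k\ell(\gamma)})$, so by \eqref{growth}
$$
\sum_{|t-T|\le1}|c^*(t)-c(t)|\le e^{(\delta-1+o(1))T}.
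$$
Since $\delta<1$, the function $c^*$ also satisfies \eqref{lower} with $\kappa=0$.

We next verify \eqref{trace} for $c^*$ and $\nu(s)=-\ord_sf$. Take $N=\delta$ in case (ii), and let $N$ be a large constant,
independent of $A$, in case (i). We claim that for every $A>0$
\begin{equation}\label{area}
D_A(r;f)+\int_{-r}^r\int_{-A}^2\Bigl|\frac{f'}f(x+iy)\Bigr|\,dx\,dy\ll_Ar^{N+1}\qquad(r\ge1).
\end{equation}
In case (ii), apply Jensen's formula and Landau's lemma \cite[\S3.9]{Ti} to $Z=Z_{X_i}$ on discs of a large fixed radius centred
at $2+iy_0$, where $|Z|\gg1$. By (Z2), for $-A\le\Re s\le2$ and $|\Im s-y_0|\le1$ we get
$$
\frac{Z'}Z(s)=\sum_z\frac1{s-z}+O\bigl((1+|y_0|)^\delta\bigr),
$$
where $z$ runs through $O((1+|y_0|)^\delta)$ zeros. As $1/|s|$ is locally integrable in the plane, \eqref{area} follows.
In case (i), argue in the same way with the entire functions in (Z1), using a disc of radius $O(r)$ about a fixed point at which
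they do not vanish.

By \eqref{area} and Fubini's theorem there is $x\in(-A,-A+\eps)$ such that $f$ has no zeros or poles on $\Re s=x$ and
$$
\int_\R\Bigl|\frac{f'}f(x+iy)\Bigr|\frac{dy}{(1+|y|)^{N+1+\eps}}<\infty.
$$
There are also arbitrarily large heights $\pm y$ at which the integral of $|f'/f|$ across the strip is polynomially bounded.
Since $\widetilde\psi$ decreases rapidly in vertical strips, we may move the contour:
\begin{align*}
\sum_tt\,c^*(t)\psi(t)&=-\frac1{2\pi i}\int_{\Re s=2}\frac{f'}f(s)\widetilde\psi(s)\,ds\\
&=\sum_{\Re s>x}\nu(s)\widetilde\psi(s)-\frac1{2\pi i}\int_{\Re s=x}\frac{f'}f(s)\widetilde\psi(s)\,ds.
\end{align*}
The last integral is bounded by a constant times the right hand side of \eqref{trace}. So is the sum of
$|\nu(s)\widetilde\psi(s)|$ over $-A<\Re s\le x$, by \eqref{area}. This proves \eqref{trace}.

We apply Proposition \ref{anal} with $h=\delta$ and $\kappa=0$. In case (i) take $\sigma_0=\delta$ and $A>2N\delta$.
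In case (ii), $\nu$ is supported on nonpositive integers by (Z2), so we may take $\sigma_0=0$; note that $A>\delta^2=Nh$.
In both cases the right hand side of \eqref{count} is positive, so $D_A(r;f)\to\infty$.
But by hypothesis and (Z1), (Z2), the function $f$ has only finitely many zeros and poles in $\Re s>-A$. This is a contradiction.
\end{proof}

A length spectrum is shared by only finitely many convex co-compact hyperbolic surfaces \cite{BJP}, and the critical exponent
$\delta$ is the largest real resonance. Hence we also obtain the following.

\begin{cor}
For any $\eps>0$, the resonances in $\Re s>-\delta^2-\eps$ determine such a surface up to finitely many isometry classes.
\end{cor}

\section{Perspectives}
We mention two questions which the method leaves open.

\subsection{The width of the strip}
The constant $2n+1$ in Theorem \ref{intro} is the exponent in Theorem \ref{local}(iii), and any improvement of that exponent
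carries over. We do not know whether every $A>0$ is admissible in Theorem \ref{intro}(ii).
By \eqref{cat} this would be best possible.

\subsection{Weighted zeta functions}
In scattering by the obstacles of Example \ref{billiard} with the Dirichlet condition, the relevant series is
$$
\eta_D(s)=\sum_\gamma\sum_{k\ge1}(-1)^{km(\gamma)}\frac{\ell(\gamma)e^{-sk\ell(\gamma)}}{|\det(1-P_\gamma^k)|^{1/2}}.
$$
It is conjectured that $\eta_D$ is never entire. Chaubet--Petkov \cite{CP} proved this for analytic boundaries; see also \cite{Ik,Pe}.
Example \ref{billiard} proves the analogous statement for all $C^\infty$ boundaries when the determinant is omitted.
It does not prove the conjecture itself, because the weights $|\det(1-P_\gamma^k)|^{-1/2}$ have no arithmetic structure to which
Proposition \ref{arith} could be applied.

\begin{thebibliography}{99}
\bibitem{BR}
C. Bhagwat and C.S. Rajan: On a spectral analog of the strong multiplicity one theorem.
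Int. Math. Res. Not. (2011) 4059--4073.
\bibitem{BS}
Y. Borns-Weil and S. Shen: Dynamical zeta functions in the nonorientable case.
Nonlinearity \textbf{34} (2021) 7322--7334.
\bibitem{BJP}
D. Borthwick, C. Judge and P.A. Perry: Selberg's zeta function and the spectral geometry of geometrically finite hyperbolic surfaces.
Comment. Math. Helv. \textbf{80} (2005) 483--515.
\bibitem{BP}
D. Borthwick and P.A. Perry: Scattering poles for asymptotically hyperbolic manifolds.
Trans. Amer. Math. Soc. \textbf{354} (2002) 1215--1231.
\bibitem{BW}
R. Bowen and P. Walters: Expansive one-parameter flows.
J. Differential Equations \textbf{12} (1972) 180--193.
\bibitem{BO}
U. Bunke and M. Olbrich: Group cohomology and the singularities of the Selberg zeta function associated to a Kleinian group.
Ann. of Math. \textbf{149} (1999) 627--689.
\bibitem{Bu}
J. Button: All Fuchsian Schottky groups are classical Schottky groups.
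Geom. Topol. Monogr. \textbf{1} (1998) 117--125.
\bibitem{CP}
Y. Chaubet and V. Petkov: Dynamical zeta functions for billiards. arXiv:2201.00683.
\bibitem{CE}
C. Conley and R. Easton: Isolated invariant sets and isolating blocks.
Trans. Amer. Math. Soc. \textbf{158} (1971) 35--61.
\bibitem{DSW}
B. Delarue, P. Sch\"utte and T. Weich: Resonances and weighted zeta functions for obstacle scattering via smooth models.
Ann. Henri Poincar\'e \textbf{25} (2024).
\bibitem{Do}
A. Dold: Fixed point indices of iterated maps. Invent. Math. \textbf{74} (1983) 419--435.
\bibitem{DG}
S. Dyatlov and C. Guillarmou: Pollicott--Ruelle resonances for open systems.
Ann. Henri Poincar\'e \textbf{17} (2016) 3089--3146.
\bibitem{DG2}
S. Dyatlov and C. Guillarmou: Afterword: Dynamical zeta functions for Axiom A flows.
Bull. Amer. Math. Soc. \textbf{55} (2018) 337--342.
\bibitem{DZ}
S. Dyatlov and M. Zworski: Dynamical zeta functions for Anosov flows via microlocal analysis.
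Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016) 543--577.
\bibitem{Fr}
D. Fried: Meromorphic zeta functions for analytic flows. Comm. Math. Phys. \textbf{174} (1995) 161--190.
\bibitem{GLP}
P. Giulietti, C. Liverani and M. Pollicott: Anosov flows and dynamical zeta functions.
Ann. of Math. \textbf{178} (2013) 687--773.
\bibitem{BJ}
Y. Guedes Bonthonneau and M. J\'ez\'equel: FBI transform in Gevrey classes and Anosov flows. arXiv:2001.03610.
\bibitem{GMT}
C. Guillarmou, M. Mazzucchelli and L. Tzou: Boundary and lens rigidity for non-convex manifolds.
Amer. J. Math. \textbf{143} (2021) 533--575.
\bibitem{GLZ}
L. Guillop\'e, K.K. Lin and M. Zworski: The Selberg zeta function for convex co-compact Schottky groups.
Comm. Math. Phys. \textbf{245} (2004) 149--176.
\bibitem{GZ}
L. Guillop\'e and M. Zworski: The wave trace for Riemann surfaces. Geom. Funct. Anal. \textbf{9} (1999) 1156--1168.
\bibitem{Hu}
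H. Huber: Zur analytischen Theorie hyperbolischer Raumformen und Bewegungsgruppen. Math. Ann. \textbf{138} (1959) 1--26.
\bibitem{Ik}
M. Ikawa: On the distribution of poles of the scattering matrix for several convex bodies.
Lecture Notes in Math. \textbf{1450}, Springer, 1990, 210--225.
\bibitem{JN}
D. Jakobson and F. Naud: On the critical line of convex co-compact hyperbolic surfaces.
Geom. Funct. Anal. \textbf{22} (2012) 352--368.
\bibitem{J1}
M. J\'ez\'equel: Local and global trace formulae for smooth hyperbolic diffeomorphisms.
J. Spectr. Theory \textbf{10} (2020) 185--249.
\bibitem{J2}
M. J\'ez\'equel: Global trace formula for ultra-differentiable Anosov flows.
Comm. Math. Phys. \textbf{385} (2021) 1771--1834.
\bibitem{JT1}
L. Jin and Z. Tao: Flat trace estimates for Anosov flows. arXiv:2204.02677.
\bibitem{JT}
L. Jin and Z. Tao: Counting Pollicott--Ruelle resonances for Axiom A flows.
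Comm. Math. Phys. \textbf{406} (2025). arXiv:2306.02297.
\bibitem{JZ}
L. Jin and M. Zworski: A local trace formula for Anosov flows, with appendices by F. Naud.
Ann. Henri Poincar\'e \textbf{18} (2017) 1--35.
\bibitem{Ke}
D. Kelmer: A refinement of strong multiplicity one for spectra of hyperbolic manifolds.
Trans. Amer. Math. Soc. \textbf{366} (2014) 5925--5961.
\bibitem{PP}
S.J. Patterson and P.A. Perry: The divisor of Selberg's zeta function for Kleinian groups.
Duke Math. J. \textbf{106} (2001) 321--390.
\bibitem{Pe}
V. Petkov: On the number of poles of the dynamical zeta functions for billiard flow. arXiv:2407.17304.
\bibitem{Ru}
H.H. Rugh: Generalized Fredholm determinants and Selberg zeta functions for Axiom A dynamical systems.
Ergodic Theory Dynam. Systems \textbf{16} (1996) 805--819.
\bibitem{Ti}
E.C. Titchmarsh: The Theory of the Riemann Zeta-Function. Second edition, Oxford University Press, 1986.
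\end{thebibliography}
\end{document}
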